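\documentclass[11pt]{amsart}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Nm}{Norm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\theoremstyle{remark}
\newtheorem{notation}{Notation}

\begin{document}

\title{Primitive divisors of binary recurrence sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
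Zsigmondy's theorem on primitive divisors has been known for binary
recurrence sequences whose terms have a cyclotomic factorization.
Using an interpolation determinant and the semistability of symmetric
powers, we show that in every non-degenerate binary recurrence
sequence, $2^{n}+3$ for example, all but $O(N^{1/2}\log^{2}N)$ of the
first $N$ terms have a primitive divisor. For sequences with coprime
coefficients and no such factorization, we also obtain an asymptotic
formula for the logarithm of the least common multiple of these terms.
\end{abstract}

\maketitle

\section{Introduction}

Let $A,B,u_{0}$ and $u_{1}$ be rational integers and put
$u_{n+2}=Au_{n+1}+Bu_{n}$ for $n \geq 0$. Suppose that $X^{2}-AX-B$
has distinct roots $\al$ and $\be$, with $|\al| \geq |\be|$. Then
\begin{displaymath}
u_{n} = a\al^{n}+b\be^{n}
\end{displaymath}
for some $a,b \in \Q(\al)$. We call $(u_{n})_{n=0}^{\infty}$ a
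{\it non-degenerate binary recurrence sequence} if $ab\al\be \neq 0$
and $\al/\be$ is not a root of unity. A prime is a {\it primitive
divisor} of a non-zero term $u_{n}$ if it divides $u_{n}$ and no
earlier non-zero term.

With $\ga=\al/\be$ and $\de=-b/a$, we have
\begin{equation}
\label{eq:connect}
u_{n} = -b\be^{n} \left( \ga^{n}/\de-1 \right).
\end{equation}
We shall say that the sequence is {\it dependent} or {\it independent}
according as $\ga$ and $\de$ are multiplicatively dependent or not.
Lucas sequences have $\de=1$ and so are dependent, whereas $2^{n}+3$
is independent.

The dependent case is classical. Zsigmondy \cite{Zs}, Carmichael
\cite{Car} and Schinzel \cite{Sch1} showed, in increasing generality,
that all sufficiently late terms of a Lucas sequence have a primitive
divisor, and Bilu, Hanrot and Voutier \cite{BHV} proved that $n>30$ is
enough. A later theorem of Schinzel \cite{Sch2} covers the other
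dependent sequences. These proofs rest on the factorization of
$X^{n}-Y^{n}$ into cyclotomic forms. It tells us which of the earlier
primes divide $u_{n}$, and to what power.

For an independent sequence we have neither piece of information.
P\'{o}lya \cite{Pol} proved that infinitely many primes divide some
term, and Chapter~6 of \cite{EPSW} surveys later work. Stewart
\cite{Ste2} has shown that the greatest prime factor of $u_{n}$
exceeds $n\exp(\log n/104\log\log n)$ for almost all $n$, but such a
prime may well divide an earlier term. Everest and Shparlinski
\cite{ES} discuss the absence of a Zsigmondy theorem for the analogous
sequences on elliptic curves. To our knowledge, it has remained open
whether the terms with a primitive divisor have density one, even for
$2^{n}+3$. We prove that they do.

Implied constants in the next three theorems depend on the sequence.

\begin{theorem}
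\label{thm:main}
Let $(u_{n})$ be a non-degenerate binary recurrence sequence.

{\rm (i)} For $N \geq 2$, the number of $n \leq N$ such that $u_{n}$
has no primitive divisor is $O(N^{1/2}\log^{2}N)$.

{\rm (ii)} Suppose that $(u_{n})$ is independent and let $\psi$ be a
positive function tending to infinity. For all $n$ outside a set of
density zero, $u_{n}$ has a primitive divisor greater than
$n^{2}/(\psi(n)\log^{2}n)$.
\end{theorem}

For the Fibonacci numbers, Matiyasevich and Guy \cite{MG} found that
$\log\lcm(u_{1},\dots,u_{N})$ is asymptotic to
$(3/\pi^{2})N^{2}\log|\al|$, and Kiss and M\'{a}ty\'{a}s \cite{KM}
extended this to Lucas sequences. We determine the corresponding
constant for independent sequences.

\begin{theorem}
\label{thm:lcm}
If $(u_{n})$ is independent and $(A,B)=1$, then
\begin{displaymath}
\log\lcm(u_{1},\dots,u_{N})
= \frac{N^{2}}{2}\log|\al| + O \left( N^{3/2}\log^{2}N \right).
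\end{displaymath}
\end{theorem}

One expects only finitely many exceptions in
Theorem~\ref{thm:main}(i). We do not prove this. The following weaker
statement does hold for every large $n$.

\begin{theorem}
\label{thm:all}
For each non-degenerate binary recurrence sequence there is a number
$c>0$ with the following property. If $n$ is sufficiently large and
${\mathcal I}$ is a subset of $\{0,\dots,n-1\}$ with at most
$cn^{1/2}/\log^{2}n$ elements, then $u_{n}$ has a prime factor which
divides no non-zero $u_{k}$ with $k \in {\mathcal I}$.
\end{theorem}

In particular, for integers $x,y,q$ with $|x| \geq 2$, $y \neq 0$ and
$q \geq 2$, all but finitely many terms of the sequence
$(x^{q^{k}}-y)_{k \geq 0}$ have a primitive divisor. This is an
unconditional case of a theorem which Gratton, Nguyen and Tucker
\cite{GNT} deduced from the $abc$ conjecture.

A counting argument of Matthews \cite{Mat} shows that few primes
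divide two of the first $N$ terms of an independent sequence. The
difficulty is that a term could be made up of very high powers of
these few primes. Yu's estimates \cite{Yu} for linear forms in
$p$-adic logarithms do not exclude this, since they grow almost
linearly with $p$. The same is true of Stewart's refinement
\cite{Ste1}. We therefore prove the following auxiliary estimate.

\begin{theorem}
\label{thm:ord}
Let $\ga$ and $\de$ be non-zero elements of a number field $F$, where
$\ga$ is not a root of unity. There is a constant $C$, depending only
on $F$, $\ga$ and $\de$, such that
\begin{displaymath}
\ord_{\fp} \left( \ga^{n}/\de-1 \right) \leq C\log^{2}n
\end{displaymath}
for every prime ideal $\fp$ of $F$ and every $n \geq 2$ with
$\ga^{n} \neq \de$.
\end{theorem}

Several ideas in its proof come from elsewhere. Stewart \cite{Ste1}
saw that one can gain by introducing auxiliary numbers. Our choice of
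them in Lemma~\ref{lem:box}, and their use in a determinant with
weighted vanishing conditions, follow the recent work of Pasten
\cite{Pas} on the $abc$ conjecture, which builds on that of Zhang
\cite{Zha}. Interpolation determinants are due to Laurent \cite{Lau}.
Semistability was brought into Diophantine approximation by Faltings
and W\"{u}stholz \cite{FW}, and our passage to high symmetric powers
is modelled on proofs of the arithmetic Bogomolov inequality, such as
\cite{Mor}. Pasten's determinant involves two points. Ours involves
about $2\log n$ points, and we divide it by a Vandermonde factor
before estimating it. These changes allow the number of auxiliary
numbers to be proportional to $n$.

The next section collects the known results that we need, along with
two applications of the box principle. In \S~3 we define a matrix and
show that its rows are independent. We estimate its minors and prove
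Theorem~\ref{thm:ord} in \S~4. Theorems~\ref{thm:main}--\ref{thm:all}
are proved in \S~5.

\section{Some Preliminary Lemmas}

\begin{notation}
Let $F$ be a number field of degree $d$. For each place $v$ of $F$,
$d_{v}$ is the local degree and $|\cdot|_{v}$ extends one of the usual
absolute values of $\Q$. The absolute logarithmic height is given by
$d\,h(x)=\sum_{v}d_{v}\log^{+}|x|_{v}$. In this section $\ga$ and
$\de$ are non-zero elements of $F$, and implied constants depend only
on $F$, $\ga$ and $\de$.
\end{notation}

\begin{lemma}
\label{lem:baker}
If $v$ is archimedean, $n \geq 2$ and $\ga^{n} \neq \de$, then
$\log|\ga^{n}/\de-1|_{v} \geq -O(\log n)$.
\end{lemma}

\begin{proof}
Apply the theorem of Baker and W\"{u}stholz \cite{BW} to a linear form
in the logarithms of $\ga$, $\de$ and $-1$ with integer coefficients
of size $O(n)$.
\end{proof}

\begin{lemma}
\label{lem:schinzel}
Suppose that $\theta \in F^{*}$ is not a root of unity and that
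$\zeta \in F$ is a root of unity. For every sufficiently large integer
$M$, there is a prime ideal $\fp$ of $F$ at which $\theta$ is a unit,
such that $\theta^{M} \equiv \zeta \bmod \fp$ while
$\theta^{M'} \not\equiv \zeta^{j} \bmod \fp$ for all $0<M'<M$ and all
$j$.
\end{lemma}

\begin{proof}
This is the theorem of Schinzel \cite{Sch2}, applied after writing
$\theta$ as a quotient of coprime integers in a finite extension of
$F$.
\end{proof}

Recall that the slope of a vector bundle on a curve is its degree
divided by its rank. A bundle is semistable if it has no non-zero
subbundle of larger slope.

\begin{lemma}
\label{lem:ss}
Let $\cE$ be a vector bundle of slope $\mu$ on a smooth projective
complex curve.

{\rm (i)} Among the subbundles of $\cE$ of maximal slope there is a
unique one of maximal rank.

{\rm (ii)} If $\cE$ is semistable, then $\Sym^{K}\cE$ is semistable of
slope $K\mu$. Hence no non-zero section of $\Sym^{K}\cE$ vanishes on a
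divisor of degree greater than $K\mu$.
\end{lemma}

\begin{proof}
See \S~6.4 of Lazarsfeld \cite{Laz}.
\end{proof}

If $\ga$ and $\de$ are units at $\fp$, we write $t(\fp)$ for the order
of the group which they generate modulo $\fp$.

\begin{lemma}
\label{lem:matthews}
Suppose that $\ga$ and $\de$ are multiplicatively independent.

{\rm (i)} If $(i,j) \neq (0,0)$, the sum of $\log\Nm\fp$ over the
prime ideals with $\ga^{i}\de^{j} \equiv 1 \bmod \fp$ is $O(|i|+|j|)$.

{\rm (ii)} For $T \geq 1$, we have
$\sum_{t(\fp) \leq T}\log\Nm\fp = O(T^{3/2})$.
\end{lemma}

\begin{proof}
This is the argument of Matthews \cite{Mat}. The sum in (i) is at most
$d\,h(\ga^{i}\de^{j}-1)$. There are more than $T$ pairs of integers in
$[0,T^{1/2}]^{2}$. So, if $t(\fp) \leq T$, then
$\ga^{i}\de^{j} \equiv 1 \bmod \fp$ for some $(i,j) \neq (0,0)$ with
$|i|,|j| \leq T^{1/2}$. Summing (i) over these pairs gives (ii).
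\end{proof}

The last lemma adapts a construction from \S~5.2 of \cite{Pas}.

\begin{lemma}
\label{lem:box}
For each $Y \geq 1$ there is an integer $Q_{0} \geq 2$, depending only
on $F$ and $Y$, with the following property. Let $\fq$ be a power of a
prime ideal $\fp$ at which $\ga$ is a unit, and suppose that
$Q=\Nm\fq \geq Q_{0}$. Let $n \geq 1$ and
$m=\lceil n/(2Q_{0}) \rceil$. Then there are distinct integers
$j_{0},\dots,j_{m-1}$ in $[0,n)$ and algebraic integers
$\rho_{0},\dots,\rho_{m-1} \in F$, prime to $\fp$, such that the
numbers $\rho_{i}\ga^{j_{i}}$ are all congruent modulo $\fq$ and
$|\rho_{i}|_{v} \leq Q^{1/d}/Y$ for all archimedean $v$.
\end{lemma}

\begin{proof}
Let $\omega_{1}=1,\omega_{2},\dots,\omega_{d}$ be an integral basis
and let $c_{1}$ be the maximum of $\sum_{k}|\omega_{k}|_{v}$ over the
archimedean places. Put $Q_{0}=\lceil 2c_{1}Y \rceil^{d}$ and
$H=\lfloor (Q/Q_{0})^{1/d} \rfloor$. Consider the
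$(2H)^{d} \geq Q/Q_{0}$ numbers $\sum_{k}b_{k}\omega_{k}$ with integers
$0 \leq b_{k}<2H$. They and their differences have all conjugates
smaller than $2Hc_{1} \leq Q^{1/d}/Y$ in absolute value. Taking norms,
we see that they are pairwise incongruent modulo $\fq$. They fall into
pairs $\rho,\rho+1$, so at least $Q/(2Q_{0})$ of them are prime to
$\fp$.

Among the products $\rho\ga^{j}$ with such a $\rho$ and $0 \leq j<n$,
at least $m$ lie in one residue class modulo $\fq$. Within this class
$j$ determines $\rho$, so the values of $j$ are distinct.
\end{proof}

\section{A Zero Estimate}

In this section and in \S\S~4.1--4.3, we fix integers
$n \geq m \geq S \geq 2$ and $e \geq 1$, together with distinct
integers $j_{0},\dots,j_{m-1}$ in $[0,n)$. Put
\begin{displaymath}
\la=(\la_{0},\dots,\la_{m-1})=\frac{1}{n}(j_{0},\dots,j_{m-1})
\hspace{3 mm} \text{ and } \hspace{3 mm}
w_{s}=\frac{S-s}{e} \text{ for $0 \leq s<S$.}
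\end{displaymath}
We write $\bw$ for the vector $(w_{0},\dots,w_{S-1},0,\dots,0)$ with
$m$ entries, and we assume that
\begin{equation}
\label{eq:w}
w = \sum_{s}w_{s} = \frac{S(S+1)}{2e} \leq \frac{m}{n}.
\end{equation}
In particular, $w \leq 1$.

Let $K$ be a large integer and let $\cM$ be the set of exponents of
the monomials of degree $K$ in $X_{0},\dots,X_{m-1}$. For
$\nu \in \cM$, $0 \leq s<S$ and $r \geq 0$, put
\begin{displaymath}
r_{s}(\nu)=\lfloor w_{s}\nu_{s} \rfloor, \hspace{5 mm}
g_{s}(r)=\lceil (r+1)/w_{s} \rceil, \hspace{5 mm}
J=\lfloor Kw/m \rfloor+1.
\end{displaymath}
Thus $r<r_{s}(\nu)$ if and only if $\nu_{s} \geq g_{s}(r)$.

Suppose that for each $0 \leq s<S$ we are given a non-zero quantity
$Z_{s}$ and a non-zero linear form $\ell_{s}=\sum_{i}U_{s,i}X_{i}$.
For $0 \leq r<r_{s}(\nu)$, let
\begin{displaymath}
P_{s,r,\nu} = X^{\nu} \left( \ell_{s}/X_{s} \right)^{g_{s}(r)}.
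\end{displaymath}
For fixed $s$ and $r$, these polynomials are a basis of the forms of
degree $K$ which are divisible by $\ell_{s}^{g_{s}(r)}$.

We define a matrix ${\mathcal A}$ with a row for each such triple
$(s,r,\nu)$ and a column for each pair $(x,y) \in \Z \times \cM$ with
$0 \leq x+\la \cdot y<J$. Its entries are
\begin{equation}
\label{eq:entry}
\binom{x}{r} Z_{s}^{x-r} \, [X^{y}]P_{s,r,\nu},
\end{equation}
where $[X^{y}]P$ denotes the coefficient of $X^{y}$ in $P$.

For the rest of this section, the $Z_{s}$ are distinct non-zero
complex numbers and all the $U_{s,i}$ are non-zero complex numbers. We
shall interpret a relation between the rows of ${\mathcal A}$ as a
section of a vector bundle. The bundle comes from a parabolic bundle
in the sense of Mehta and Seshadri \cite{MS}, but we describe it
directly on a covering.

Let $\pi: {\mathcal C} \rightarrow \mathbf{P}^{1}$ be the smooth
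projective Galois covering whose function field is generated over
$\C(Z)$ by $Z^{1/n}$ and the $(Z-Z_{s})^{1/e}$. Inside the space of
linear forms in $X_{0},\dots,X_{m-1}$ over $\C({\mathcal C})$, let
$\cE_{0}$ be the trivial bundle with basis $Z^{\la_{i}}X_{i}$. Let
$\cE$ be obtained from $\cE_{0}$ by adjoining the local section
$(Z-Z_{s})^{-w_{s}}\ell_{s}$ at the points above each $Z_{s}$. Both
bundles are stable under the Galois group, and
$\deg\cE=w\deg\pi$.

\begin{lemma}
\label{lem:bundle}
The bundle $\cE$ is semistable.
\end{lemma}

\begin{proof}
Let $\cF$ be the subbundle given by Lemma~\ref{lem:ss}(i) and let $k$
be its rank. Being unique, $\cF$ is Galois stable. Its generic fibre
therefore comes from a $\C(Z)$-subspace $\cV$ of
$\bigoplus_{i}\C(Z)X_{i}$. Put $\cF_{0}=\cF \cap \cE_{0}$.

The elements of $\cV$ with coefficients in $\C[Z,Z^{-1}]$ form a free
direct summand of $\bigoplus_{i}\C[Z,Z^{-1}]X_{i}$ of rank $k$. Call
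$x-\la_{i}$ the level of the monomial $Z^{x}X_{i}$. Distinct monomials
have distinct levels, and all levels lie in $n^{-1}\Z$. Define the
width of a non-zero element to be the difference between the highest
and the lowest level occurring in it. Choose a basis
$b_{1},\dots,b_{k}$ of our module whose total width $W$ is least.

The highest monomials of $b_{1},\dots,b_{k}$ involve $k$ different
variables $X_{i}$. For if two of them involved the same variable, we
could reduce the width of the wider element by subtracting from it a
monomial multiple of the other. The same holds for the lowest
monomials. Now the $b_{l}$ are a local basis of $\cF_{0}$ away from
the points above $0$ and $\infty$. After dividing each $b_{l}$ by $Z$
to the power of its lowest (respectively highest) level, we obtain a
local basis above $0$ (respectively $\infty$). Hence
\begin{displaymath}
\deg\cF_{0}=-W\deg\pi.
\end{displaymath}

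Since no $U_{s,i}$ is zero, a local section of $\cE$ which is not in
$\cE_{0}$ has a pole in every coordinate. So, if $\cV$ lies in a
coordinate hyperplane, then $\cF=\cF_{0}$ and $\deg\cF \leq 0$.
Otherwise, the $b_{l}$ contain at least $m$ monomials between them,
whence $W \geq (m-k)/n$. As $\cF/\cF_{0}$ embeds in $\cE/\cE_{0}$, we
find from (\ref{eq:w}) that
\begin{displaymath}
\frac{\deg\cF}{\deg\pi} \leq w-\frac{m-k}{n} \leq \frac{kw}{m}.
\end{displaymath}
In both cases the slope of $\cF$ is at most that of $\cE$.
\end{proof}

\begin{lemma}
\label{lem:zero}
The rows of ${\mathcal A}$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose that $(c_{s,r,\nu})$ is a non-trivial relation between the
rows. Then
\begin{displaymath}
\Psi = \sum_{s,r,\nu}
\frac{c_{s,r,\nu}P_{s,r,\nu}}{(Z-Z_{s})^{r+1}}
= \sum_{y \in \cM}\Psi_{y}(Z)X^{y}
\end{displaymath}
has a pole at some $Z_{s}$. The relation says that, for each column
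$(x,y)$, the residues of $Z^{x}\Psi_{y}$ at $Z_{0},\dots,Z_{S-1}$ add
up to zero.

Let $\Lambda_{y}$ be the sum of the principal parts of
$Z^{-\lfloor \la \cdot y \rfloor}\Psi_{y}$ at these points. The
columns with a given $y$ have $x=i-\lfloor \la \cdot y \rfloor$ with
$0 \leq i<J$. Thus the finite residues of $Z^{i}\Lambda_{y}$ add up to
zero for these $i$, and so $\Lambda_{y}=O(Z^{-J-1})$ at infinity. Put
\begin{displaymath}
\Phi = \sum_{y \in \cM}
Z^{\lfloor \la \cdot y \rfloor+1}\Lambda_{y}(Z)X^{y}.
\end{displaymath}
Then $\Phi-Z\Psi$ is regular on $\C^{*}$, so $\Phi \neq 0$. Since
$w_{s}g_{s}(r) \geq r+1$, each $P_{s,r,\nu}/(Z-Z_{s})^{r+1}$ is a
section of $\Sym^{K}\cE$ above $\C^{*}$, and hence so is $\Phi$.

Above $0$ and $\infty$, the $Z^{\la \cdot y}X^{y}$ are a local basis of
$\Sym^{K}\cE$. The coordinates of $\Phi$ in this basis are regular
above $0$ and are $O(Z^{-J})$ above $\infty$. So $\Phi$ is a global
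section which vanishes on a divisor of degree
$J\deg\pi>(Kw/m)\deg\pi$. This contradicts Lemmas~\ref{lem:ss}(ii) and
\ref{lem:bundle}.
\end{proof}

\section{The Determinant}

We now regard the $Z_{s}$ and $U_{s,i}$ as indeterminates. Let
$\Delta \in \Z[Z_{s}^{\pm 1},U_{s,i}]$ be any non-zero minor of
${\mathcal A}$ which uses all the rows. The symbols $O$ and $o$ in
this section refer to $K \rightarrow \infty$ with all the other data
fixed. They are uniform in the choice of $\Delta$.

Let $R$ be the cardinality of $\cM$ and put
\begin{displaymath}
L=\frac{RK^{2}}{m(m+1)}, \hspace{3 mm} \text{ so that } \hspace{3 mm}
R \left( \frac{K}{m} \right)^{2} = \left( 1+\frac{1}{m} \right) L.
\end{displaymath}
For $s \neq s'$, the mean values over $\cM$ of $\nu_{s}$,
$\nu_{s}\nu_{s'}$ and $\nu_{s}(\nu_{s}-1)$ are, respectively,
\begin{displaymath}
\frac{K}{m}, \hspace{5 mm} \frac{K(K-1)}{m(m+1)}
\hspace{3 mm} \text{ and } \hspace{3 mm} \frac{2K(K-1)}{m(m+1)}.
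\end{displaymath}
Since $r_{s}(\nu)=w_{s}\nu_{s}+O(1)$ and $g_{s}(r)=r/w_{s}+O(1)$, we
obtain
\begin{align*}
M_{s} & = \sum_{\nu}r_{s}(\nu) = R \left( w_{s}K/m+O(1) \right), \\
C_{ss'} & = \sum_{\nu}r_{s}(\nu)r_{s'}(\nu) = w_{s}w_{s'}L+o(L), \\
D_{s} & = \sum_{\nu}\sum_{r<r_{s}(\nu)}g_{s}(r) = w_{s}L+o(L).
\end{align*}
Here $M_{s}$ is the number of rows with first index $s$, and $\Delta$
is homogeneous of degree $D_{s}$ in
$U_{s}=(U_{s,0},\dots,U_{s,m-1})$. We also put $M=\sum_{s}M_{s}$ and
\begin{equation}
\label{eq:D}
D = \sum_{s}sD_{s} = \frac{S-1}{3}\,wL+o(L),
\end{equation}
where we have used $\sum_{s}s(S-s)=(S-1)S(S+1)/6$.

\subsection{Removing a Vandermonde Factor}

\begin{lemma}
\label{lem:vdm}
We have $\Delta=V\Theta$, where
\begin{displaymath}
V=\prod_{s<s'}(Z_{s'}-Z_{s})^{C_{ss'}}
\hspace{3 mm} \text{ and } \hspace{3 mm}
\Theta \in \Z[Z_{s}^{\pm 1},U_{s,i}].
\end{displaymath}
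\end{lemma}

\begin{proof}
Put $\ell_{i}=X_{i}$ for $i \geq S$. Then $\ell_{0},\dots,\ell_{m-1}$
is a basis of the linear forms over $\Q(U)$. Replacing every
$P_{s,r,\nu}$ by $\ell^{\nu}$ is a change of basis for each $s$ and
$r$, so it multiplies $\Delta$ by a non-zero element of $\Q(U)$. The
row $(s,r,\nu)$ becomes ${\bf a}_{\nu}^{(r)}(Z_{s})/r!$, where
${\bf a}_{\nu}(Z)$ is the vector with entries $Z^{x}[X^{y}]\ell^{\nu}$.

Fix $s<s'$ and expand the rows with first index $s'$ by Taylor's
formula,
\begin{displaymath}
\frac{{\bf a}_{\nu}^{(r)}(Z_{s'})}{r!}
= \sum_{r' \geq r}\binom{r'}{r}(Z_{s'}-Z_{s})^{r'-r}\,
\frac{{\bf a}_{\nu}^{(r')}(Z_{s})}{r'!}.
\end{displaymath}
In a non-zero term of the resulting expansion of the determinant, the
$r_{s'}(\nu)$ values of $r'$ which belong to a given $\nu$ are
distinct and at least $r_{s}(\nu)$. The exponents $r'-r$ therefore add
up to at least $C_{ss'}$. So $V$ divides $\Delta$ over $\Q(U)$, and
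Gauss' lemma completes the proof.
\end{proof}

\subsection{The Size of the Quotient}

For a monomial $\prod_{s}Z_{s}^{\xi_{s}}U_{s}^{\eta_{s}}$, where
$\xi_{s} \in \Z$ and $\eta_{s}$ is a multi-index, define
\begin{displaymath}
\tau_{s}=\xi_{s}+\la \cdot \eta_{s}
\hspace{3 mm} \text{ and } \hspace{3 mm}
\tau=\sum_{s}s\tau_{s}.
\end{displaymath}
If $\sigma$ is a real linear function of the exponents and $P \neq 0$,
we let $\osc(\sigma,P)$ be the difference between the largest and the
smallest value of $\sigma$ on the monomials of $P$. Notice that
$\osc(\sigma,PP')=\osc(\sigma,P)+\osc(\sigma,P')$. We write $\|P\|$
for the sum of the absolute values of the coefficients of $P$.

\begin{lemma}
\label{lem:size}
{\rm (i)}
$\displaystyle \osc(\tau,\Theta) \leq \frac{(S-1)w^{2}}{4m}L+o(L)$.

{\rm (ii)} $\log\|\Theta\| \leq (2\log m+5)wL+o(L)$.
\end{lemma}

\begin{proof}
(i) A non-zero entry (\ref{eq:entry}) is an integer multiple of a
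single monomial. The value of $\tau_{s}$ on it is $x+\la \cdot y$ plus
a number which depends only on the row.

For $1 \leq k<S$, put
\begin{displaymath}
\sigma_{k}=\sum_{s \geq k}\tau_{s}, \hspace{5 mm}
w'=\sum_{s \geq k}w_{s}, \hspace{5 mm}
\mu=\frac{1}{R}\sum_{s \geq k}M_{s}=\frac{w'K}{m}+O(1).
\end{displaymath}
Up to a constant, the value of $\sigma_{k}$ on a monomial of $\Delta$
is the sum of $x+\la \cdot y$ over $R\mu$ distinct columns. For each
$y$, the values of $x+\la \cdot y$ lie in $[0,J)$ and differ by
integers. By convexity, the sum is at least $R\mu(\mu-1)/2$ and at
most $R\mu J-R\mu(\mu-1)/2$. Hence
\begin{displaymath}
\osc(\sigma_{k},\Delta) \leq R\mu(J-\mu+1)
= \left( 1+\frac{1}{m} \right) w'(w-w')L+o(L).
\end{displaymath}
On the other hand,
\begin{displaymath}
\osc(\sigma_{k},V)=\sum_{s<k \leq s'}C_{ss'}=w'(w-w')L+o(L).
\end{displaymath}
Subtracting, we get $\osc(\sigma_{k},\Theta) \leq w^{2}L/(4m)+o(L)$.
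Since $\tau=\sigma_{1}+\dots+\sigma_{S-1}$, this proves (i).

(ii) Consider a row and write $g=g_{s}(r)$. We have $r<g \leq K$ and
$|x| \leq K$, so
\begin{displaymath}
\left| \binom{x}{r} \right| \leq \frac{(2K)^{r}}{r!}
\leq m^{g}\exp(2K/m).
\end{displaymath}
The norms $\|\cdot\|$ of the entries of this row therefore add up to
at most $Jm^{2g}\exp(2K/m)$. Since $M \leq RKw/m$ and $m \geq 2$,
multiplying over the rows gives
\begin{displaymath}
\log\|\Delta\| \leq (2\log m+3)wL+o(L).
\end{displaymath}

On the monomials of $\Delta$, $\tau_{s}$ varies by at most $M_{s}J$
and $0 \leq \la \cdot \eta_{s} \leq D_{s}$. Thus
\begin{displaymath}
E = \sum_{s}\osc(\xi_{s},\Theta) \leq \sum_{s}\osc(\xi_{s},\Delta)
\leq MJ+\sum_{s}D_{s} \leq \frac{5}{2}wL+o(L).
\end{displaymath}
Give the $U_{s,i}$ any values of modulus one. As $V$ has Mahler
measure one, $\Theta$ and $\Delta$ have the same Mahler measure in the
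variables $Z_{s}$, and it is at most $\|\Delta\|$. By Mahler's
inequality \cite{Mah}, the norm $\|\cdot\|$ of a polynomial is at most
its measure multiplied by $2$ to the sum of its partial degrees. So
$|\Theta| \leq 2^{E}\|\Delta\|$ whenever all the variables have
modulus one, and each coefficient of $\Theta$ satisfies the same
bound. The number of monomials of $\Theta$ is at most a fixed power of
$K$. As $(5/2)\log 2<2$, (ii) follows.
\end{proof}

\subsection{Divisibility of the Quotient}

\begin{lemma}
\label{lem:padic}
Let $\fq=\fp^{k}$, where $\fp$ is a prime ideal of $F$ and $k \geq 1$.
Let $z$ and $f_{0},\dots,f_{m-1}$ be elements of $F$ which are units
at $\fp$, with $z \equiv 1 \bmod \fq^{e}$ and
$f_{i} \equiv f_{0} \bmod \fq$ for all $i$. Then the value $\theta$ of
$\Theta$ at $Z_{s}=z^{s}$, $U_{s,i}=f_{i}^{s}$ satisfies
\begin{displaymath}
\ord_{\fp}\theta \geq k(D-eSM).
\end{displaymath}
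\end{lemma}

\begin{proof}
Put $v=k^{-1}\ord_{\fp}$ and choose $\varpi \in F$ with $v(\varpi)=1$.
By homogeneity we may suppose that $f_{0}=1$, so that
$f_{i}=1+\varpi h_{i}$ with $v(h_{i}) \geq 0$. Take indeterminates
$T_{s}$ and $G_{l,i}$, for $0 \leq s<S$ and $0 \leq l,i<m$, and
substitute
\begin{equation}
\label{eq:subst}
Z_{s}=1+\varpi^{e}T_{s}, \hspace{5 mm}
\ell_{s}=\sum_{l=0}^{s}\binom{s}{l}\varpi^{l}W_{l},
\hspace{3 mm} \text{ where } W_{l}=\sum_{i}G_{l,i}X_{i}.
\end{equation}
Extend $v$ to the Gauss valuation of $F(T,G)$, and pass to the
completion. We recover $\theta$ by giving the indeterminates integral
values, namely $T_{s}=(z^{s}-1)/\varpi^{e}$ and $G_{l,i}=h_{i}^{l}$.
Moreover, $\Theta$ becomes a polynomial in $T$ and $G$ after
multiplication by powers of the units $Z_{s}$. So it suffices to prove
that $v(\Theta) \geq D-eSM$ after the substitution (\ref{eq:subst}).

The determinant of $(G_{l,i})$ is a unit, so the $W_{l}$ are a basis
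of the linear forms over the valuation ring. Hence $v(\Delta)$ does
not change when we replace each $P_{s,r,\nu}$ by
$W^{\nu}(\ell_{s}/W_{s})^{g}$, where $g=g_{s}(r)$. In this polynomial,
the term $W^{\kappa}$ of $\ell_{s}^{g}$ gives rise to a monomial
$W^{\nu'}$ with
$\bw \cdot \nu'=\bw \cdot \nu+\bw \cdot \kappa-gw_{s}$. Since
$l=S-ew_{l}$ for $l<S$, its coefficient has valuation at least
\begin{displaymath}
\sum_{l}l\kappa_{l} = Sg-e\,\bw \cdot \kappa
= sg-e\,\bw \cdot (\nu'-\nu).
\end{displaymath}
We also have the convergent expansion
\begin{displaymath}
\binom{x}{r}Z_{s}^{x-r}
= \sum_{r' \geq r}\binom{x}{r'}\binom{r'}{r}(\varpi^{e}T_{s})^{r'-r}.
\end{displaymath}

Put $\phi(r,\nu)=r-\bw \cdot \nu$, and let ${\bf b}_{r',\nu'}$ be the
integral vector with entries $\binom{x}{r'}[X^{y}]W^{\nu'}$. We have
shown that the row $(s,r,\nu)$ is a combination of the
${\bf b}_{r',\nu'}$ whose coefficients have valuations at least
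\begin{displaymath}
sg_{s}(r)+e \left( \phi(r',\nu')-\phi(r,\nu) \right).
\end{displaymath}
Expanding the determinant by multilinearity, we find that
\begin{equation}
\label{eq:val}
v(\Delta) \geq D + e \left(
\min_{{\mathcal B}}\sum_{(r',\nu') \in {\mathcal B}}\phi(r',\nu')
- \sum_{(s,r,\nu)}\phi(r,\nu) \right),
\end{equation}
where ${\mathcal B}$ runs over the sets of $M$ distinct pairs
$(r',\nu')$ with $r' \geq 0$.

Let $r(\nu)=\sum_{s}r_{s}(\nu)$ and let ${\mathcal B}_{0}$ consist of
the $M$ pairs with $r'<r(\nu')$. As
$\bw \cdot \nu-S<r(\nu) \leq \bw \cdot \nu$, we have $\phi<0$ on
${\mathcal B}_{0}$ and $\phi>-S$ elsewhere. So the minimum in
(\ref{eq:val}) falls short of the sum over ${\mathcal B}_{0}$ by at
most $SM$. With ${\mathcal B}_{0}$ in place of the minimizing set, the
quantity in parentheses is
\begin{displaymath}
\sum_{\nu} \left( \binom{r(\nu)}{2}-\sum_{s}\binom{r_{s}(\nu)}{2}
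\right) = \sum_{s<s'}C_{ss'}.
\end{displaymath}
But $v(V)=e\sum_{s<s'}C_{ss'}$. Therefore
$v(\Theta)=v(\Delta)-v(V) \geq D-eSM$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ord}}

Define $Y$ by
\begin{displaymath}
\log Y=3+h(\ga)+2h(\de),
\end{displaymath}
let $Q_{0}$ be as in Lemma~\ref{lem:box}, and put
\begin{displaymath}
m=\lceil n/(2Q_{0}) \rceil, \hspace{5 mm}
S=\lfloor 2\log n \rfloor+7, \hspace{5 mm} e=Q_{0}S(S+1).
\end{displaymath}
Then $w=1/(2Q_{0})$, so (\ref{eq:w}) holds.

Let $z=\ga^{n}/\de$ and suppose that $\ord_{\fp}(z-1)>0$. Finitely
many values of $n$ can be absorbed into $C$, so we may assume that $n$
is large in terms of $F$, $\ga$ and $\de$. Then $m \geq S$ and $z$ is
not a root of unity. Also $\ga$ and $\de$ are units at $\fp$, because
$n\ord_{\fp}\ga=\ord_{\fp}\de$. Let $\fq=\fp^{k}$ be the first power
of $\fp$ whose norm $Q$ is at least $Q_{0}$. As
$k \leq 1+\log Q_{0}/\log 2$, it is enough to derive a contradiction
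from
\begin{displaymath}
z \equiv 1 \bmod \fq^{e}.
\end{displaymath}

Choose $j_{i}$ and $\rho_{i}$ by Lemma~\ref{lem:box} and put
$f_{i}=\rho_{i}\ga^{j_{i}}$. By Lemma~\ref{lem:zero}, for each large
$K$ we can choose the minor $\Delta$ so that it does not vanish at
$Z_{s}=z^{s}$, $U_{s,i}=f_{i}^{s}$. The value $\theta$ of $\Theta$ at
this point is then a non-zero element of $F$.

Consider a monomial of $\Theta$ and put $\xi=\sum_{s}s\xi_{s}$ and
$\eta=\sum_{s}s\eta_{s}$. Its value is
$z^{\xi}\ga^{n\la \cdot \eta}\rho^{\eta}$. Since $\ga^{n}=z\de$, the
logarithm of its absolute value at a place $v$ is
\begin{displaymath}
\tau\log|z|_{v}+(\la \cdot \eta)\log|\de|_{v}+\log|\rho^{\eta}|_{v}.
\end{displaymath}
The entries of $\eta$ are non-negative and add up to $D$, so
$0 \leq \la \cdot \eta \leq D$. Let $\tau_{*}$ be the least value of
$\tau$ on the monomials of $\Theta$ and let
$\Omega=\osc(\tau,\Theta)$. Then
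\begin{align*}
\log|\theta|_{v} \leq {} & \tau_{*}\log|z|_{v}+\Omega\log^{+}|z|_{v}
+ D\log^{+}|\de|_{v} \\
& + \epsilon_{v} \left( \log\|\Theta\|+D\log(Q^{1/d}/Y) \right),
\end{align*}
where $\epsilon_{v}$ is $1$ if $v$ is archimedean and $0$ otherwise.

At the place belonging to $\fp$, the right-hand side is zero. There we
use Lemma~\ref{lem:padic} instead, which gives
$d_{v}\log|\theta|_{v} \leq -D\log Q+o(L)$. We multiply the other
inequalities by $d_{v}$, add, and apply the product formula to
$\theta$ and to $z$. The terms $D\log Q$ cancel, leaving
\begin{displaymath}
D \left( \log Y-h(\de) \right) \leq \Omega\,h(z)+\log\|\Theta\|+o(L).
\end{displaymath}

Now divide by $wL$ and let $K \rightarrow \infty$. By (\ref{eq:D}) and
Lemma~\ref{lem:size},
\begin{displaymath}
(S-1) \left( \frac{\log Y-h(\de)}{3}-\frac{w\,h(z)}{4m} \right)
\leq 2\log m+5.
\end{displaymath}
From (\ref{eq:w}) we have $w\,h(z)/m \leq h(z)/n \leq h(\ga)+h(\de)$,
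so the expression in the large parentheses is at least $1$. Thus
$S-1 \leq 2\log n+5$, contrary to our choice of $S$. This proves
Theorem~\ref{thm:ord}.

\section{Primitive Divisors}

Let $(u_{n})$ be a non-degenerate binary recurrence sequence, let
$F=\Q(\al)$ and put $z_{n}=\ga^{n}/\de$. Implied constants now depend
only on the sequence. Let $\cP$ be the finite set of rational primes
which lie below a prime ideal at which one of $a,b,\al,\be$ is not a
unit. By (\ref{eq:connect}), if $\fp$ lies above $p \notin \cP$, then
\begin{equation}
\label{eq:ord}
\ord_{\fp}u_{n}=\ord_{\fp}(z_{n}-1).
\end{equation}

\subsection{Dependent Sequences}

We check that Lemma~\ref{lem:schinzel} provides a primitive divisor
for every large $n$. This gives Theorems~\ref{thm:main}(i) and
\ref{thm:all} for dependent sequences.

The group $\Gamma$ generated by $\ga$ and $\de$ has rank one. So it is
generated by a root of unity $\zeta$, of order $t$ say, and an element
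$\theta$ of infinite order. Replacing $\theta$ by its inverse if
necessary, we can write $z_{n}=\zeta^{c_{n}}\theta^{M_{n}}$, where
$M_{n}$ is a strictly increasing linear function of $n$. The quotient
of $\Gamma$ by $z_{n}$ is generated by $\ga$ and hence is cyclic, so
$\gcd(c_{n},M_{n},t)=1$. We can therefore choose $0 \leq i<t$ such
that $\zeta'=\zeta^{iM_{n}-c_{n}}$ has order $t$. With
$\theta'=\zeta^{i}\theta$, we have $z_{n}=(\theta')^{M_{n}}/\zeta'$.

Only finitely many pairs $(\theta',\zeta')$ occur. So, for large $n$,
Lemma~\ref{lem:schinzel} gives a prime ideal $\fp$ with
$z_{n} \equiv 1 \bmod \fp$ and $z_{k} \not\equiv 1 \bmod \fp$ whenever
$0<M_{k}<M_{n}$. These ideals are distinct for distinct $n$, so the
rational prime $p$ below $\fp$ tends to infinity with $n$. For large
$n$, it lies outside $\cP$ and divides none of the finitely many
non-zero $u_{k}$ with $M_{k} \leq 0$. By (\ref{eq:ord}), $p$ is a
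primitive divisor of $u_{n}$.

\subsection{Independent Sequences}

From now on the sequence is independent, so none of its terms is zero.
Let $u_{n}'$ be the largest positive divisor of $u_{n}$ with no prime
factor in $\cP$.

\begin{lemma}
\label{lem:terms}
For $n \geq 2$, we have $\ord_{p}u_{n}'=O(\log^{2}n)$, uniformly in
$p$, and
\begin{displaymath}
\log u_{n}'=n\,h(\ga)+O(\log^{2}n).
\end{displaymath}
\end{lemma}

\begin{proof}
The first statement follows from (\ref{eq:ord}) and
Theorem~\ref{thm:ord}. For the second, we use
\begin{displaymath}
\sum_{v}d_{v}\log^{+}\frac{1}{|z_{n}-1|_{v}} = d\,h(z_{n}-1)
= dn\,h(\ga)+O(1).
\end{displaymath}
The archimedean places contribute $O(\log n)$ to the sum, by
Lemma~\ref{lem:baker}. The places above $\cP$ contribute
$O(\log^{2}n)$, by Theorem~\ref{thm:ord}. The remaining places
contribute $d\log u_{n}'$.
\end{proof}

For each $p \notin \cP$, fix a prime ideal $\fp$ above $p$ and write
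$t(p)=t(\fp)$. If $p$ divides $u_{n}$, then
$\de \equiv \ga^{n} \bmod \fp$, so $t(p)$ is the order of $\ga$ modulo
$\fp$. In that case
\begin{equation}
\label{eq:period}
p \mid u_{k} \text{ if and only if } k \equiv n \bmod t(p).
\end{equation}

Given $N \geq 2$ and $2 \leq n \leq N$, write $u_{n}'=x_{n}y_{n}$,
where $x_{n}$ is composed of the primes with $t(p) \leq N$ and $y_{n}$
of those with $t(p)>N$.

\begin{lemma}
\label{lem:split}
The $y_{n}$ are pairwise relatively prime, and each prime factor of
$y_{n}$ is a primitive divisor of $u_{n}$. Moreover,
\begin{displaymath}
\sum_{n=2}^{N}\log x_{n} = O \left( N^{3/2}\log^{2}N \right).
\end{displaymath}
\end{lemma}

\begin{proof}
By (\ref{eq:period}), a prime with $t(p)>N$ divides at most one of
$u_{0},\dots,u_{N}$, and a prime with $t(p) \leq N$ divides at most
$2N/t(p)$ of them. The first statement follows at once. By
Lemma~\ref{lem:terms}, the sum is at most a constant multiple of
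\begin{displaymath}
N\log^{2}N \sum_{t(p) \leq N}\frac{\log p}{t(p)}.
\end{displaymath}
On splitting the range of $t(p)$ at the powers of $2$ and applying
Lemma~\ref{lem:matthews}(ii), we see that this last sum is
$O(N^{1/2})$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main}--\ref{thm:all}}

Let $N$ be large and $y \geq 1$. Let ${\mathcal N}$ be the set of $n$
in $(N/2,N]$ for which $u_{n}$ has no primitive divisor greater than
$y$. For these $n$, the numbers $y_{n}$ are pairwise relatively prime
and have no prime factor greater than $y$. So Lemma~\ref{lem:terms}
and Chebyshev's estimate give
$\sum_{n \in {\mathcal N}}\log y_{n}=O(y\log^{2}N)$. We also have
$\log u_{n}' \geq N\,h(\ga)/3$ for each $n \in {\mathcal N}$, and
$h(\ga)>0$. Together with Lemma~\ref{lem:split}, this shows that
\begin{displaymath}
|{\mathcal N}| = O \left( \left( N^{1/2}+y/N \right) \log^{2}N \right).
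\end{displaymath}
Taking $y=1$ and summing over $N,N/2,N/4,\dots$, we obtain
Theorem~\ref{thm:main}(i). For part (ii), let $y$ be the maximum of
$1$ and the values of $n^{2}/(\psi(n)\log^{2}n)$ on $(N/2,N]$. Then
$y=o(N^{2}/\log^{2}N)$, so $|{\mathcal N}|=o(N)$, and we sum in the
same way.

Suppose next that $(A,B)=1$. Then $\al$ and $\be$ are relatively prime
algebraic integers, so $h(\ga)=\log|\al|$. The least common multiple
of $u_{1},\dots,u_{N}$ is divisible by $y_{2} \dotsm y_{N}$ and
divides $u_{1} \dotsm u_{N}$. By Lemmas~\ref{lem:terms} and
\ref{lem:split}, the logarithm of the first product is
$(N^{2}/2)\log|\al|+O(N^{3/2}\log^{2}N)$. The logarithm of the
absolute value of the second is at most $(N^{2}/2)\log|\al|+O(N)$.
This proves Theorem~\ref{thm:lcm}.

Finally, let $0 \leq k<n$. By the box principle, there is a pair
$(i,j) \neq (0,0)$ with $|i|,|j| \leq n^{1/2}$ and
$i+nj \equiv 0 \bmod (n-k)$. If $p \notin \cP$ divides both $u_{n}$
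and $u_{k}$, then $\ga^{n-k} \equiv 1$ and $\de \equiv \ga^{n}$ modulo
$\fp$, so that $\ga^{i}\de^{j} \equiv 1 \bmod \fp$. By
Lemma~\ref{lem:matthews}(i), the sum of $\log p$ over these primes is
$O(n^{1/2})$. By Lemma~\ref{lem:terms}, they contribute
$O(n^{1/2}\log^{2}n)$ to $\log u_{n}'$. Hence, if $c$ is small enough,
the primes which divide some $u_{k}$ with $k \in {\mathcal I}$
contribute at most $n\,h(\ga)/2$. For large $n$ this is less than
$\log u_{n}'$, which proves Theorem~\ref{thm:all}.

\begin{thebibliography}{99}

\bibitem{BW}
A. Baker and G. W\"{u}stholz,
{\it Logarithmic forms and group varieties},
J. Reine Angew. Math. {\bf 442} (1993), 19--62.

\bibitem{BHV}
Yu. Bilu, G. Hanrot and P. M. Voutier,
{\it Existence of primitive divisors of Lucas and Lehmer numbers},
J. Reine Angew. Math. {\bf 539} (2001), 75--122.

\bibitem{Car}
R. D. Carmichael,
{\it On the numerical factors of the arithmetic forms
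$\al^{n} \pm \be^{n}$},
Ann. of Math. (2) {\bf 15} (1913), 30--70.

\bibitem{EPSW}
G. Everest, A. van der Poorten, I. Shparlinski and T. Ward,
{\it Recurrence Sequences},
Math. Surveys Monogr. {\bf 104}, Amer. Math. Soc., 2003.

\bibitem{ES}
G. Everest and I. E. Shparlinski,
{\it Prime divisors of sequences associated to elliptic curves},
Glasgow Math. J. {\bf 47} (2005), 115--122.

\bibitem{FW}
G. Faltings and G. W\"{u}stholz,
{\it Diophantine approximations on projective spaces},
Invent. Math. {\bf 116} (1994), 109--138.

\bibitem{GNT}
C. Gratton, K. Nguyen and T. J. Tucker,
{\it $ABC$ implies primitive prime divisors in arithmetic dynamics},
Bull. London Math. Soc. {\bf 45} (2013), 1194--1208.

\bibitem{KM}
P. Kiss and F. M\'{a}ty\'{a}s,
{\it An asymptotic formula for $\pi$},
J. Number Theory {\bf 31} (1989), 255--259.

\bibitem{Lau}
M. Laurent,
{\it Linear forms in two logarithms and interpolation determinants},
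Acta Arith. {\bf 66} (1994), 181--199.

\bibitem{Laz}
R. Lazarsfeld,
{\it Positivity in Algebraic Geometry II},
Springer, 2004.

\bibitem{Mah}
K. Mahler,
{\it On some inequalities for polynomials in several variables},
J. London Math. Soc. {\bf 37} (1962), 341--344.

\bibitem{MG}
Yu. V. Matiyasevich and R. K. Guy,
{\it A new formula for $\pi$},
Amer. Math. Monthly {\bf 93} (1986), 631--635.

\bibitem{Mat}
C. R. Matthews,
{\it Counting points modulo $p$ for some finitely generated subgroups
of algebraic groups},
Bull. London Math. Soc. {\bf 14} (1982), 149--154.

\bibitem{MS}
V. B. Mehta and C. S. Seshadri,
{\it Moduli of vector bundles on curves with parabolic structures},
Math. Ann. {\bf 248} (1980), 205--239.

\bibitem{Mor}
A. Moriwaki,
{\it Inequality of Bogomolov--Gieseker type on arithmetic surfaces},
Duke Math. J. {\bf 74} (1994), 713--761.

\bibitem{Pas}
H. Pasten,
{\it A bound related to the $abc$ conjecture},
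arXiv:2612.02284 (2026).

\bibitem{Pol}
G. P\'{o}lya,
{\it Arithmetische Eigenschaften der Reihenentwicklungen rationaler
Funktionen},
J. Reine Angew. Math. {\bf 151} (1921), 1--31.

\bibitem{Sch1}
A. Schinzel,
{\it Primitive divisors of the expression $A^{n}-B^{n}$ in algebraic
number fields},
J. Reine Angew. Math. {\bf 268/269} (1974), 27--33.

\bibitem{Sch2}
A. Schinzel,
{\it An extension of the theorem on primitive divisors in algebraic
number fields},
Math. Comp. {\bf 61} (1993), 441--444.

\bibitem{Ste1}
C. L. Stewart,
{\it On divisors of Lucas and Lehmer numbers},
Acta Math. {\bf 211} (2013), 291--314.

\bibitem{Ste2}
C. L. Stewart,
{\it On prime factors of terms of binary recurrence sequences},
Acta Arith. {\bf 209} (2023), 173--189.

\bibitem{Yu}
K. Yu,
{\it $p$-adic logarithmic forms and a problem of Erd\H{o}s},
Acta Math. {\bf 211} (2013), 315--382.

\bibitem{Zha}
R. Zhang,
{\it A subexponential upper bound for $\log c$ in the $abc$
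conjecture},
preprint (2026), as cited in \cite{Pas}.

\bibitem{Zs}
K. Zsigmondy,
{\it Zur Theorie der Potenzreste},
Monatsh. Math. Phys. {\bf 3} (1892), 265--284.

\end{thebibliography}

\end{document}
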